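\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\title{Holonomies of minimal surfaces in hyperbolic three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Rep}{\mathfrak{X}}
\newcommand{\Teich}{\mathcal{T}}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\diag}{\mathrm{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{BigThm}{Main Theorem}
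\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\begin{document}

\begin{abstract}
We show that, for a closed oriented surface $S$ of genus at least $2$, the holonomies of equivariant minimal immersions $\tilde S\to\Hyp^3$ contain a dense open subset of the $\SL(2,\C)$ character variety of $S$.
\end{abstract}

\maketitle

\section*{Introduction}

Throughout, $S$ is a closed oriented surface whose genus $g$ is at least $2$. An \emph{equivariant minimal immersion} is an immersion $f:\tilde S\to\Hyp^3$ with vanishing mean curvature that is equivariant under a representation of $\pi_1(S)$ into $\PSL(2,\C)$, called its \emph{holonomy}. In other words, it realises $S$ as a minimal surface in a germ of hyperbolic $3$-manifold. Since $S$ is spin and the normal bundle of $f$ is trivial, the holonomy lifts to $\SL(2,\C)$. It is always irreducible, so a lift is a point of the variety $\Rep$ of conjugacy classes of irreducible representations $\pi_1(S)\to\SL(2,\C)$.

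The moduli space of these immersions was introduced by Uhlenbeck \cite{Uhl83}. Taubes \cite{Tau04} proved that it is a manifold of dimension $12g-12$, which is also the real dimension of $\Rep$, and studied its holonomy map. Describing the image of this map is the three-dimensional counterpart of Goldman's problem on holonomies of branched hyperbolic metrics.

The image contains the quasi-Fuchsian representations, for which one can minimize the area. It is not all of $\Rep$. For a unitary representation the equivariant harmonic map is constant, and for a representation into $\SL(2,\R)$ it takes values in a plane, so that it can be an immersion only if the representation is Fuchsian. Away from quasi-Fuchsian space a general representation has dense image, and minimizing sequences may degenerate. This leaves the following question.

\begin{question}
Is a general representation of $\pi_1(S)$ into $\SL(2,\C)$ the holonomy of a minimal immersion?
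\end{question}

The purpose of this article is to answer it positively, in the topological sense.

\begin{BigThm}
There is a dense open subset of $\Rep$ every point of which is the holonomy of an equivariant minimal immersion $\tilde S\to\Hyp^3$.
\end{BigThm}

Thus the closure of the set of holonomies in the $\PSL(2,\C)$ character variety is exactly the component of liftable representations. The theorem does not decide whether a given representation is a holonomy, and we do not prove that the exceptional set has measure zero.

\subsection{Two regimes}

Our starting point is the proof by Deroin and Tholozan \cite{DT26} that representations into $\PSL(2,\R)$ of Euler class $3-2g$ are holonomies of branched hyperbolic metrics. Their energy functional is not proper, so they follow a minimizing sequence modulo the mapping class group, letting the representation move with it. The limit is a conformal map, possibly on a nodal surface. They return to the original representation by an openness principle, and by adjusting a twist parameter along each pinched curve.

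We use the same two mechanisms. Their explicit hyperbolic blocks have no analogue for minimal surfaces, and we replace them with the holomorphic symplectic geometry of $\Rep$. Let $U$ be the open set of representations that cannot be approximated by holonomies of minimal immersions. We show that $U$ is empty by distinguishing two regimes.

In the first, some representation in $U$ sends a simple closed curve to an elliptic element, so that this curve can be pinched with bounded energy. We show that the \emph{complex} twist parameter along such a curve can then be changed at will without leaving $U$ (Lemma \ref{l:twist}). Composing these twists releases further twist parameters (Lemma \ref{l:boundary twist}), and eventually leads to a unitary representation. This is impossible, because minimal immersions can shrink to any unitary representation (Proposition \ref{p:unitary}).

In the second, all simple closed curves are loxodromic on $U$. Twisting then shows that minimizing sequences cannot pinch, and a normal family argument shows that their limit representations still belong to $U$ (Lemma \ref{l:orbit closure}). The limiting conformal map may have branch points. Their total order is even because the holonomy lifts to $\SL(2,\C)$. We merge them in pairs (Lemma \ref{l:merging}) and remove them by a small deformation (Lemma \ref{l:even}).

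\subsection{Notes and references}

The existence of least area surfaces in incompressible homotopy classes is due to Sacks--Uhlenbeck \cite{SU82} and Schoen--Yau \cite{SY79}. Goldman--Wentworth \cite{GW07} and Labourie \cite{Lab08} proved that the energy functional is proper for convex cocompact and for well-displacing representations, which gives a branched minimal surface. In the opposite direction, one can construct minimal immersions from holomorphic data, by solving the Gauss equation \cite{Uhl83,HL12} or through Higgs bundles \cite{LM19}, but then the holonomy is not prescribed. Representations whose energy has no critical point are constructed in \cite{BDK26} in the complex hyperbolic setting. We know of no earlier result implying that holonomies of minimal immersions are dense in $\Rep$.

For $\PSL(2,\R)$, Lin \cite{Lin26} proved that a representation all of whose simple closed curves are hyperbolic has a branched developing map. Our second regime is a complex relative of this statement. Lin and Markovi\'c \cite{LM26} use the mapping class group in another realisation problem for $\SL(2,\C)$, that of holomorphic connections on the trivial bundle. The representations in the second regime are not classified (see \cite{SS06,MW26}), and we do not need to classify them.

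Several tools are borrowed. Passing from Dehn twists to twist flows along elliptic curves is the method of Goldman--Xia \cite{GX11}, Previte--Xia \cite{PX02} and March\'e--Wolff \cite{MW16} for real groups. Normal families of trace functions go back to Sullivan \cite{Sul85}. The surgery that moves a branch point comes from \cite{Tan94,CDF14}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Preliminaries on the character variety}

\subsection{Trace functions}

Write $\pi=\pi_1(S)$. Let $\overline\Rep$ be the affine variety of characters of representations $\pi\to\SL(2,\C)$. Its open subset $\Rep$ is a connected complex manifold of dimension $6g-6$, with tangent spaces $H^1(\pi,\mathfrak{sl}_2)$. It carries a holomorphic symplectic form $\omega$ invariant under the mapping class group $\MCG(S)$ \cite{Gol84,Gol88}. The irreducible unitary representations form a totally real analytic submanifold $\Rep^u$ of real dimension $6g-6$.

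A \emph{curve} will always be an essential simple closed curve. For $\gamma\in\pi$ we set $t_\gamma(\rho)=\Tr\rho(\gamma)$. If $\gamma\neq1$, this function is non-constant, as one sees on Fuchsian representations, and hence open. A matrix is \emph{elliptic} if its trace lies in $(-2,2)$ and \emph{loxodromic} if its trace lies outside $[-2,2]$. Its translation length in $\Hyp^3$ is $2|\log|\lambda||$, where $\lambda$ is an eigenvalue.

The next lemma is the argument of \cite{GX11}.

\begin{lem}\label{l:generators}
Let $g_1,\dots,g_n$ be simple loops that meet only at their base point. The trace of any word in the $g_i$ is a polynomial in the traces of finitely many simple closed curves, each of which runs exactly once along one, two or three of the loops.
\end{lem}

\begin{proof}
It is classical that the traces of the words $g_i$, $g_ig_j$, $g_ig_jg_k$ with $i<j<k$ generate the trace ring. Permuting or inverting the letters of such a word changes its trace only by a sign and a polynomial in traces of shorter words. So it suffices to find one simple closed curve running once along each loop of a given subfamily. Smooth the base point so as to get an embedded multicurve, then merge its components by further smoothings near the base point.
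\end{proof}

In particular, the traces of finitely many curves embed $\overline\Rep$ as a closed subvariety of an affine space.

\subsection{Generic representations}

\begin{defi}
A representation $\rho$ is \emph{generic} if $t_\gamma(\rho)\neq\pm2$ for every $\gamma\neq1$.
\end{defi}

Under a generic representation, non-trivial elements have infinite order. Moreover, the images of two non-commuting elements have no common eigenline, since their commutator would have trace $2$.

\begin{lem}\label{l:generic}
Generic representations are dense in $\Rep$, in $\Rep^u$, and in $t_c^{-1}((-2,2))$ for every curve $c$.
\end{lem}

\begin{proof}
The non-generic ones form a countable union of complex hypersurfaces. Such a hypersurface is nowhere dense in $\Rep$, and also in the maximal totally real submanifold $\Rep^u$. Since $t_c$ is open and has countably many critical values, every non-empty open subset of $t_c^{-1}((-2,2))$ contains a piece of real hypersurface, which no complex hypersurface can contain. Baire's theorem concludes.
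\end{proof}

\subsection{Twist flows}

Let $c$ be a curve and let $Z$ commute with $\rho(c)$. If $c$ separates, \emph{twisting $\rho$ by $Z$} means conjugating by $Z$ the restriction of $\rho$ to one side of $c$. If $c$ is the first element of a standard system of generators $a_1,b_1,\dots,a_g,b_g$, it means replacing $\rho(b_1)$ by $\rho(b_1)Z$.

By \cite{Gol86}, the Hamiltonian flow of $t_c$ is, up to a constant rescaling of time, the twist by $\exp(tC_0)$, where $C_0$ is the traceless part of $\rho(c)$. A line preserved by the twisted representation is preserved by $\rho(c)$, hence by $\exp(tC_0)$, hence by $\rho$. The flow is therefore defined on $\Rep$ for all complex times. It preserves the trace of every curve disjoint from $c$. We call its orbits the \emph{twist orbits} along $c$.

When $t_c$ ranges in a disc avoiding $\pm2$, we can choose an eigenvalue $\lambda$ of $\rho(c)$ as a holomorphic function of $t_c$. For $u\in\C^*$, we write $u\cdot\rho$ for the twist by the matrix of determinant $1$ that commutes with $\rho(c)$ and acts by $u$ on its $\lambda$-eigenline. This holomorphic action of $\C^*$ has the twist orbits as orbits. With a suitable normalization of $\omega$, the Hamiltonian flow of $\log\lambda$ is $\rho\mapsto e^t\cdot\rho$. The Dehn twist $T_c$ acts by
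\begin{equation}\label{eq:Dehn}
T_c^n(\rho)=\lambda(\rho)^n\cdot\rho .
\end{equation}

We will twice use the following identity, where $Z_u=\diag(u,u^{-1})$:
\begin{equation}\label{eq:trace}
\Tr(GZ_uHZ_u^{-1})=G_{11}H_{11}+G_{22}H_{22}+G_{21}H_{12}\,u^2+G_{12}H_{21}\,u^{-2}.
\end{equation}

\begin{lem}\label{l:crossing}
The twist orbit of a generic representation along any curve $c$ contains a representation that sends some non-separating curve to an elliptic element.
\end{lem}

\begin{proof}
A non-constant Laurent polynomial omits at most one value. So we only need a non-separating curve whose trace is not constant on the orbit. Diagonalize $\rho(c)$.

If $c$ is non-separating, take a curve $b$ meeting it once and set $B=\rho(b)$. Then $t_b=B_{11}u+B_{22}u^{-1}$ on the orbit. The two coefficients cannot both vanish, since $t_{b^2}(\rho)\neq-2$.

If $c$ separates, take the union of two non-separating arcs, one on each side of $c$. This curve is non-separating and represents a product $\gamma\gamma'$, where neither factor commutes with $c$. Its trace is given by \eqref{eq:trace} with $G=\rho(\gamma)$ and $H=\rho(\gamma')$. The off-diagonal entries of $G$ and $H$ are non-zero by genericity.
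\end{proof}

\section{Minimal immersions and Higgs bundles}

\subsection{The energy functional}

Let $\Teich$ be the Teichm\"uller space of $S$. For $(X,\rho)\in\Teich\times\Rep$, there is a unique $\rho$-equivariant harmonic map $f_{X,\rho}:\tilde X\to\Hyp^3$, and it minimizes the energy $\frac12\int|df|^2$ among equivariant maps \cite{Don87,Cor88}. By the implicit function theorem it depends smoothly on $(X,\rho)$. Its energy $\EE(X,\rho)$ is invariant under the diagonal action of $\MCG(S)$. The point $X$ is critical for $\EE(\cdot,\rho)$ exactly when $f_{X,\rho}$ is weakly conformal \cite{SU82,SY79}, and the energy then equals the area. A non-constant weakly conformal harmonic map is a minimal immersion outside finitely many \emph{branch points} of $S$. The \emph{order} of a branch point is the order of vanishing of $df$.

Denote by $\ell_\rho(c)$ the translation length of $\rho(c)$. If $X$ contains an annulus of modulus $M$ with core $c$, the Cauchy--Schwarz inequality on its core circles gives
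\begin{equation}\label{eq:annulus}
\EE(X,\rho)\geq\tfrac12\,M\,\ell_\rho(c)^2 .
\end{equation}

\subsection{The space of minimal immersions}

For fixed $X$, with canonical bundle $K$, the non-abelian Hodge correspondence is a homeomorphism between $\Rep$ and the moduli space of stable $\SL(2,\C)$-Higgs bundles $(E,\Phi)$ \cite{Hit87,Don87,Cor88}. Unitary representations correspond to $\Phi=0$. The differential of $f_{X,\rho}$ is a constant multiple of $\Phi+\Phi^*$, and the map is weakly conformal exactly when $\Phi$ is nilpotent.

Suppose that $\Phi$ is nilpotent and non-zero, and let $N\subset E$ be its kernel line bundle. Then $\Phi$ is a section of $N^2K$, whose divisor $D$ is the branch divisor. In particular,
\begin{equation}\label{eq:parity}
\deg D=2\deg N+2g-2\quad\text{is even.}
\end{equation}

If $D=0$, then $L=N^{-1}$ is a square root of $K$. The bundle $E$ is an extension of $L$ by $L^{-1}$, with class $\eta\in H^1(X,K^{-1})$, and $\Phi$ is the composition $E\to L=L^{-1}K\to E\otimes K$. Conversely, every triple $(X,L,\eta)$ defines such a Higgs bundle. It is stable, because its only invariant line subbundle has negative degree. Hence equivariant minimal immersions, with a lift of their holonomy, are parametrized by the space $\HH$ of these triples (see \cite{LM19}). This is a union of $2^{2g}$ holomorphic vector bundles of rank $3g-3$ over $\Teich$. The zero sections consist of the totally geodesic immersions.

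The holonomy map $\hol:\HH\to\Rep$ is real analytic. Indeed, the linearization of Hitchin's equation at a stable Higgs bundle is invertible, so the analytic implicit function theorem applies.

\begin{prop}\label{p:etale}
The map $\hol$ is a local diffeomorphism on a dense open subset $\HH'$ of $\HH$.
\end{prop}

\begin{proof}
Near a point of a zero section, the principal curvatures lie in $(-1,1)$. By \cite[Theorem 3.3]{Uhl83}, the holonomy is then quasi-Fuchsian, and the surface is embedded in the quotient manifold and is its only closed minimal surface. So $\hol$ is injective near that point. The two manifolds have the same dimension, so invariance of domain and Sard's theorem show that the Jacobian of $\hol$ does not vanish identically there. The Jacobian is analytic, and every component of $\HH$ contains a zero section.
\end{proof}

Taking for $\HH'$ the set of all regular points, we define
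\[
\mathcal O=\hol(\HH').
\]
This set is open and invariant under $\MCG(S)$, and its closure $\overline{\mathcal O}$ in $\Rep$ contains $\hol(\HH)$. The Main Theorem will follow from the equality $\overline{\mathcal O}=\Rep$. We first exhibit two families of points of $\overline{\mathcal O}$.

\subsection{Branch points of even order}

For a square root $L$ of $K$ and $s\in H^0(X,E\otimes L)$, let $\Phi_s$ be the nilpotent Higgs field $v\mapsto\det(s,v)\,s$.

\begin{lem}\label{l:even}
If $s\neq0$ and $(E,\Phi_s)$ is stable, the corresponding representation belongs to $\overline{\mathcal O}$. This applies to the holonomy $\rho\in\Rep$ of any non-constant weakly conformal harmonic map whose branch points all have even order.
\end{lem}

\begin{proof}
Near a zero of $s$ of order $d$, choose a coordinate $z$, a frame of $L$ and a unimodular holomorphic frame of $E$ in which $s=(z^d,0)$. Let $\chi$ be a cut-off function supported in the chart and equal to $1$ near $0$. Set
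\[
s_\epsilon=\begin{pmatrix}z^d\\ \epsilon\chi\end{pmatrix},\qquad
\bar\partial_\epsilon=\bar\partial-\epsilon\begin{pmatrix}0&0\\ z^{-d}\,\bar\partial\chi&0\end{pmatrix},
\]
and do this at every zero of $s$. The operator $\bar\partial_\epsilon$ defines a holomorphic bundle $E_\epsilon$ with trivial determinant, and $\bar\partial_\epsilon s_\epsilon=0$. For $\epsilon\neq0$ the section $s_\epsilon$ has no zero, so $(E_\epsilon,\Phi_{s_\epsilon})$ is a point of $\HH$. These Higgs bundles converge to $(E,\Phi_s)$, which proves the first assertion.

For the second, write the branch divisor as $D=2D'$. Then $L=N^{-1}(D')$ is a square root of $K$, and the inclusion $N(-D')\to E$ is a section $s$ of $E\otimes L$. The fields $\Phi$ and $\Phi_s$ have the same kernel and the same divisor, so they agree after rescaling $s$.
\end{proof}

\subsection{Unitary representations}

We use the following result of Previte and Xia \cite{PX02} (see also \cite{GT25}).

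\begin{thm}\label{t:PX}
A representation of $\pi$ with dense image in $\SU(2)$ has dense $\MCG(S)$-orbit in $\Rep^u$.
\end{thm}

\begin{prop}\label{p:unitary}
We have $\Rep^u\subset\overline{\mathcal O}$.
\end{prop}

\begin{proof}
Fix $X$ and $L$. In the projective moduli space of semistable rank two bundles with trivial determinant, the condition $H^0(E\otimes L)\neq0$ defines an ample divisor $\Theta$ \cite{DN89}, of dimension $3g-4$. The strictly semistable bundles form an irreducible variety of dimension $g\leq3g-4$. It is not contained in $\Theta$, because $H^0(M\otimes L)=0$ for a general line bundle $M$ of degree $0$. Hence $\Theta$ meets the stable locus, which is identified with $\Rep^u$, in a set of real dimension $6g-8$.

An irreducible unitary representation whose image is not dense has finite image or normalizes a maximal torus. Those of the first kind are countable, and those of the second kind form finitely many families of real dimension $2g-2<6g-8$. So there is a stable $E\in\Theta$ whose unitary monodromy $\rho$ has dense image.

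Take $s\neq0$ in $H^0(E\otimes L)$. The stable Higgs bundles $(E,\Phi_{ts})$ converge to $(E,0)$ as $t\to0$, so $\rho\in\overline{\mathcal O}$ by Lemma \ref{l:even}. Since $\overline{\mathcal O}$ is closed and invariant, Theorem \ref{t:PX} concludes.
\end{proof}

\section{Twisting along elliptic curves}

An open set is \emph{regular} if it is the interior of its closure. In this section, $U$ is a regular open subset of $\Rep$ invariant under $\MCG(S)$. Our aim is the following statement.

\begin{prop}\label{p:elliptic}
If some representation in $U$ sends a curve to an elliptic element, then $U$ meets $\Rep^u$.
\end{prop}

\subsection{The twist parameter of an elliptic curve}

\begin{lem}\label{l:twist}
Let $\rho\in U$, and let $c$ be a curve such that $\rho(c)$ is elliptic of infinite order. Then $U$ contains the twist orbit of $\rho$ along $c$.
\end{lem}

\begin{proof}
Set $\lambda_0=\lambda(\rho)$. Choose $\delta>0$ and an open neighbourhood $V$ of $\rho$ such that $e^w\cdot V\subset U$ whenever $|w|<\delta$. Since $\lambda_0$ is an irrational rotation, there is $J\geq1$ such that every point of the unit circle has the form $e^{i\theta}\lambda_0^j$ with $|\theta|<\delta/3$ and $0\leq j\leq J$. Shrink $V$ so that $\lambda=\lambda_0e^z$ on $V$, with $|z|<\delta/(3J)$.

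Fix $u\in\C^*$, and let $\sigma\in V$ be such that $\lambda=\lambda(\sigma)$ has modulus different from $1$. Since $0<|\log|\lambda||<\delta/3$, we can write $u=\lambda^ne^rv$ with $n\in\Z$, $|r|<\delta/3$ and $|v|=1$. Writing $v=e^{i\theta}\lambda_0^j=e^{i\theta-jz}\lambda^j$, we obtain $u=\lambda^{n+j}e^w$ with $|w|<\delta$. By \eqref{eq:Dehn},
\[
u\cdot\sigma=T_c^{\,n+j}(e^w\cdot\sigma)\in U.
\]
These points $\sigma$ are dense in $V$, because $t_c$ is open. So the open set $u\cdot V$ lies in the closure of $U$, and therefore in $U$.
\end{proof}

\subsection{The twist parameter of the boundary of a handle}

Let $a,b$ be two curves meeting once, completed to a standard system of generators. The curve $c=[a,b]=aba^{-1}b^{-1}$ bounds a one-holed torus. Suppose that $\tau=t_c\neq\pm2$, and conjugate so that $C=\rho(c)=\diag(s^2,s^{-2})$.

Let $A\in\SL(2,\C)$ have trace $x\neq\pm2$. The equation $[A,B]=C$ says that $B$ conjugates $A^{-1}$ to $A^{-1}C$. It has a solution if and only if $\Tr(A^{-1}C)=x$, that is, if and only if
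\begin{equation}\label{eq:A}
A=\begin{pmatrix}sp&\beta\\ \gamma&p/s\end{pmatrix},\qquad p=\frac{x}{s+s^{-1}},\qquad \beta\gamma=p^2-1=\frac{x^2}{\tau+2}-1 .
\end{equation}
The solutions $B$ then form one coset of the centralizer of $A$, which is a twist orbit along $a$. Likewise, for fixed $B$ of trace different from $\pm2$, the solutions $A$ form a twist orbit along $b$.

\begin{lem}\label{l:boundary twist}
Let $\rho\in U$. Suppose that $\rho(a)$ is elliptic of infinite order and that $\tau=t_c(\rho)$ is not real. Then $U$ contains the twist orbit of $\rho$ along $c$.
\end{lem}

\begin{proof}
We keep the images of the other generators fixed, and call a solution of $[A,B]=C$ \emph{good} if the resulting representation is in $U$. For $x,y\in(-2,2)$ and $\beta,\beta'\in\C^*$, set $p=x/(s+s^{-1})$, $q=y/(s+s^{-1})$ and
\[
A(x,\beta)=\begin{pmatrix}sp&\beta\\ (p^2-1)/\beta&p/s\end{pmatrix},\qquad
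B(y,\beta')=\begin{pmatrix}q/s&\beta'\\ (q^2-1)/\beta'&sq\end{pmatrix}.
\]
Since $\tau\notin\R$, we have $p^2\neq1$ and $q^2\neq1$. In particular, $\rho(a)$ has the form $A(x,\beta)$. Twisting along $c$ multiplies $\beta$ by an arbitrary non-zero constant.

Let $I\subset(-2,2)$ be the dense set of traces of elliptic elements of infinite order. By Lemma \ref{l:twist}, for $x\in I$ the goodness of a solution $(A(x,\beta),B)$ depends only on $\beta$. This defines an open set $\Omega_x\subset\C^*$ of good values of $\beta$. In the same way, for $y\in I$ we get a set $\Omega'_y$ of good values of $\beta'$. We must prove that $\Omega_x=\C^*$ for $x=t_a(\rho)$, knowing that this set is not empty.

Put $m=s-s^{-1}$ and $z=\beta/(s\beta')$. For $A=A(x,\beta)$ and $B=B(y,\beta')$, the off-diagonal entries of $AB$ and $CBA$ always agree. The diagonal entries agree exactly when
\[
(q^2-1)z-(p^2-1)z^{-1}=mpq .
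\]
The discriminant of this equation is
\[
R^2=m^2p^2q^2+4(p^2-1)(q^2-1)=\frac{(x^2-4)(y^2-4)+4(\tau-2)}{\tau+2}.
\]
It does not vanish on the square $(-2,2)^2$. We can thus choose a continuous square root $R$, and obtain a nowhere vanishing solution
\[
z(x,y)=\frac{R+mpq}{2(q^2-1)} .
\]
For $x,y\in I$ we then have $\Omega_x=s\,z(x,y)\,\Omega'_y$. So all the sets $\Omega_x$ have the same stabilizer $H$ in $\C^*$, and $H$ contains the numbers
\begin{equation}\label{eq:rectangle}
\frac{z(x,y)\,z(x',y')}{z(x,y')\,z(x',y)}=\exp\int_x^{x'}\!\!\int_y^{y'}\partial_x\partial_y\log z
\qquad(x,x',y,y'\in I).
\end{equation}

Differentiating the formula for $z$ gives
\[
\partial_p\log z=\frac{p}{p^2-1}-\frac{mq}{(p^2-1)R},
\qquad
\partial_x\partial_y\log z=\frac{4m}{(\tau+2)R^3}.
\]
The number $(\tau+2)R^2$ has constant non-zero imaginary part and non-constant real part. Hence the values of $\partial_x\partial_y\log z$ span $\C$ over $\R$.

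The preimage of $\overline H$ under $\exp$ is a closed subgroup of $\C$. By continuity it contains the double integrals in \eqref{eq:rectangle} for all rectangles of the square. These form a connected set containing $0$, so they lie in the identity component, which is a real subspace. Shrinking the rectangles shows that this subspace contains all the values of $\partial_x\partial_y\log z$. Thus $H$ is dense in $\C^*$. A non-empty open set invariant under a dense subgroup is all of $\C^*$.
\end{proof}

\subsection{Spanning a level set of the trace}

Fix a non-separating curve $a$. Let $\mathcal C$ be the family consisting of $a$ and of the curves $[a,b]$, for all curves $b$ meeting $a$ once. The twist flows along the curves of $\mathcal C$ preserve $t_a$.

\begin{lem}\label{l:span}
At a generic representation, the Hamiltonian vector fields of the functions $t_c$, $c\in\mathcal C$, span a space of dimension at least $6g-7$.
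\end{lem}

\begin{proof}
We show that the tangent vectors $v$ killed by all the $dt_c$ form a space of dimension at most $1$.

Let $d$ be a non-separating curve disjoint from $a$ and not isotopic to it. Choose a curve $b$ meeting each of $a$ and $d$ once. The curves $T_d^n(b)$ meet $a$ once, and for a suitable based representative of $d$ they represent $d^nb$. Diagonalize $\rho(d)=\diag(\mu,\mu^{-1})$. Formula \eqref{eq:trace}, with $G=\rho(a)$ and $H=\rho(ba^{-1}b^{-1})$, gives
\[
t_{[a,d^nb]}=P_0+P_+\mu^{2n}+P_-\mu^{-2n}\qquad(n\in\Z).
\]
Here $\mu$, $P_0$ and $P_\pm$ are holomorphic near $\rho$. By genericity, $P_\pm(\rho)\neq0$ and $\mu^4\neq1$. Differentiate along $v$. The five sequences $1$, $\mu^{\pm2n}$, $n\mu^{\pm2n}$ are linearly independent, and the coefficient of $n\mu^{2n}$ is $2P_+\,d\mu(v)/\mu$. Hence $dt_d(v)=0$.

The fundamental group $\pi'$ of $S$ cut along $a$ is freely generated by $a,a_2,b_2,\dots,a_g,b_g$. The curves that Lemma \ref{l:generators} produces from these loops are disjoint from $a$ and non-zero in $H_1(S,\Z)$. So $dt_\gamma(v)=0$ for every $\gamma\in\pi'$. Since $\rho|_{\pi'}$ is irreducible, $v$ restricts to zero in $H^1(\pi',\mathfrak{sl}_2)$. By the Mayer--Vietoris sequence, $v$ lies in the image of the line $H^0(\langle a\rangle,\mathfrak{sl}_2)$.
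\end{proof}

Fix a curve $b$ meeting $a$ once. For $x\in(-2,2)$, set
\[
\Sigma_x=\bigl\{\rho\in\Rep \bigm| t_a(\rho)=x,\ t_{[a,b]}(\rho)\notin\{2,\,-2,\,x^2-2\}\bigr\}.
\]
To build a point of $\Sigma_x$, one first chooses the images of $a_2,\dots,b_g$ in a non-empty Zariski open subset of $\SL(2,\C)^{2g-2}$. One then chooses $A$ on the conic \eqref{eq:A}, which is a copy of $\C^*$, and finally $B$ in a coset of a torus. It follows that $\Sigma_x$ is a connected complex manifold of dimension $6g-7$. Letting $x$ vary shows that $t_a$ is a submersion along it.

Every generic representation with $t_a=x$ belongs to $\Sigma_x$. Indeed, $t_{[a,b]}=x^2-2$ would mean that $\beta\gamma=0$ in \eqref{eq:A}, so that $\rho(a)$ and $\rho([a,b])$ would share an eigenline.

\begin{proof}[Proof of Proposition \ref{p:elliptic}]
By Lemma \ref{l:generic}, the set $U$ contains a generic representation with an elliptic curve. By Lemmas \ref{l:twist} and \ref{l:crossing}, it contains a representation with an elliptic non-separating curve $a$, which we can again take generic. Hence $U$ meets $\Sigma_x$ for all $x$ in a non-empty open interval. The function $t_a$ takes every value of $(-2,2)$ on $\Rep^u$. By Lemma \ref{l:generic}, we can therefore find $x$ and a generic $\rho_0\in\Rep^u\cap\Sigma_x$ such that $U$ meets $\Sigma_x$. We will prove that $\rho_0\in U$.

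Let $\Sigma'$ be the set of points of $\Sigma_x$ where the vector fields of Lemma \ref{l:span} span the tangent space. It contains $\rho_0$, so its complement is a proper analytic subset. Hence $\Sigma'$ is connected and dense in $\Sigma_x$, and it meets $U$. The orbits of the local flows of these fields are open in $\Sigma'$, so there is only one. Denoting by $\Psi^c_t$ the Hamiltonian flow of $t_c$, we obtain $c_1,\dots,c_n\in\mathcal C$ such that the entire maps
\[
\rho_j(t)=\Psi^{c_j}_{t_j}\circ\dots\circ\Psi^{c_1}_{t_1}(\rho_0),\qquad t\in\C^n,
\]
satisfy $\rho_n(t)\in U$ for $t$ in a non-empty open set.

Consider the entire functions $\tau_j(t)=t_{c_j}(\rho_j(t))$. We can choose $t$ in that open set so that every non-constant $\tau_j$ takes a non-real value at $t$. A constant $\tau_j$ equals $t_{c_j}(\rho_0)$, which is the trace of an elliptic element of infinite order. This is always the case when $c_j=a$.

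Now $\rho_{j-1}(t)$ lies in the twist orbit of $\rho_j(t)$ along $c_j$. If $\rho_j(t)\in U$, it follows that $\rho_{j-1}(t)\in U$: we apply Lemma \ref{l:twist} when $\tau_j$ is constant, and Lemma \ref{l:boundary twist} otherwise. By descending induction, $\rho_0\in U$.
\end{proof}

\section{Minimizing the energy over an orbit closure}

In this section, $U$ is a non-empty open subset of $\Rep$, invariant under $\MCG(S)$, on which no curve is ever elliptic. Since trace functions are open, every curve is loxodromic on $U$. We prove the following.

\begin{prop}\label{p:loxodromic}
Some $\rho\in U$ is the holonomy of a non-constant weakly conformal harmonic map all of whose branch points have even order.
\end{prop}

\subsection{Orbit closures stay in $U$}

Fix a generic $\rho_0\in U$, and let $Z$ be the closure of its $\MCG(S)$-orbit in the affine variety $\overline\Rep$.

\begin{lem}\label{l:orbit closure}
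There is $\epsilon>0$ such that $\ell_\rho(c)\geq\epsilon$ for every $\rho\in Z$ and every curve $c$. Moreover, $Z\subset U$.
\end{lem}

\begin{proof}
Let $B\subset U$ be a coordinate ball centred at $\rho_0$. For each curve $c$, the eigenvalue of modulus greater than $1$ can be written on $B$ as $e^{h_c}$, where $h_c$ is holomorphic and $2\Re h_c=\ell_\rho(c)>0$. On the concentric ball of relative radius $r<1$, the Borel--Carath\'eodory inequality gives
\begin{equation}\label{eq:BC}
|h_c-h_c(\rho_0)|\leq\frac{2r}{1-r}\,\Re h_c(\rho_0).
\end{equation}

Suppose that $\ell_{\rho_0}(c_n)\to0$ for a sequence of curves $c_n$. By \eqref{eq:BC} and Cauchy's estimates, the Hamiltonian vector fields of the $h_{c_n}$ tend to $0$ uniformly on compact subsets of $B$. For $n$ large, the twist $e^t\cdot\rho_0$ along $c_n$ thus belongs to $B$ for all $|t|\leq4$. The corresponding values of $e^t$ cover a fundamental domain of $\C^*$ for multiplication by $e^{h_{c_n}(\rho_0)}$. By \eqref{eq:Dehn}, the whole twist orbit of $\rho_0$ along $c_n$ lies in $U$, which contradicts Lemma \ref{l:crossing}. This proves the first assertion at $\rho_0$. It extends to $Z$ by invariance and continuity. In particular $t_{[a_1,b_1]}\neq2$ on $Z$, so $Z\subset\Rep$.

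Now let $\rho=\lim\phi_n(\rho_0)$, with $\phi_n\in\MCG(S)$. For every curve $c$, the numbers $\Re h_{\phi_n^{-1}c}(\rho_0)$ are bounded. By \eqref{eq:BC}, the functions $t_c\circ\phi_n$ are then locally uniformly bounded on $B$. By Lemma \ref{l:generators} and Montel's theorem, a subsequence of the maps $\phi_n|_B$ converges to a holomorphic map $\psi:B\to\overline\Rep$ with $\psi(\rho_0)=\rho$.

Near $\rho_0$, the map $\psi$ takes values in $\Rep$ and preserves $\omega$, so it is a local biholomorphism. By Hurwitz's theorem, $\rho\in\phi_n(B)\subset U$ for $n$ large in the subsequence.
\end{proof}

\begin{lem}\label{l:minimum}
The function $\EE$ attains its infimum on $\Teich\times Z$. The set $\mathcal M$ of its minimum points is compact modulo $\MCG(S)$.
\end{lem}

\begin{proof}
Let $(X_n,\rho_n)$ be a sequence in $\Teich\times Z$ with bounded energy. By \eqref{eq:annulus} and Lemma \ref{l:orbit closure}, the essential annuli in the $X_n$ have bounded modulus. By the collar lemma and Mumford's compactness theorem, we can apply mapping classes and extract a subsequence so that $X_n$ converges. Then \eqref{eq:annulus} bounds $\ell_{\rho_n}(c)$ for each fixed curve $c$. By Lemma \ref{l:generators}, a further subsequence of $(\rho_n)$ converges in $Z$.
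\end{proof}

\subsection{Merging branch points}

Let $(X,\rho)\in\mathcal M$ and $f=f_{X,\rho}$. The map $f$ is weakly conformal, and it is not constant since $\rho$ is not unitary.

It also has least area among $\rho$-equivariant maps. Indeed, given a smooth equivariant map $F$, add a small multiple of a fixed metric to the tensor induced by $F$. For the resulting conformal structure, the energy of $F$ exceeds its area by an arbitrarily small amount. Lipschitz maps are handled by approximation.

We can therefore apply the interior regularity theorem of Osserman, Alt and Gulliver \cite{Oss70,Alt72,Gul73}. The case of a Riemannian target is in \cite{Gul73}.

\begin{thm}\label{t:Gulliver}
Let $f$ be a non-constant weakly conformal harmonic map from a disc to a Riemannian $3$-manifold, which minimizes area among maps of the disc with the same boundary values. Then $f$ has no true interior branch point: near each interior point, it is a cyclic branched covering of an embedded disc.
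\end{thm}

We call a branch point \emph{odd} if its order is odd.

\begin{lem}\label{l:merging}
For some $(X,\rho)\in\mathcal M$, the map $f_{X,\rho}$ has no odd branch point.
\end{lem}

\begin{proof}
Consider a disc in $S$ whose boundary contains no branch point. Along the boundary, the images of the two coordinate vectors, together with the unit normal, define a loop in the frame bundle of $\Hyp^3$. Its class in $\pi_1(\mathrm{SO}(3))=\Z/2\Z$ is the number of odd branch points in the disc modulo $2$. This class does not change under $\mathcal C^1$-small perturbations. Hence, along a convergent sequence in $\mathcal M$, each odd branch point of the limit is a limit of odd branch points.

Let $n$ be the smallest number of odd branch points on $\mathcal M$, and let $\mathcal M'\subset\mathcal M$ be the set where it is attained. By the previous paragraph, $\mathcal M'$ is closed, and the $n$ odd branch points vary continuously on it. Suppose that $n>0$. Then $n\geq2$ by \eqref{eq:parity}.

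On $\mathcal M'$, let $\delta>0$ denote the smallest distance between two odd branch points, for the path metric induced by $f_{X,\rho}$ on $S$. The induced tensors vary continuously and have only finitely many zeros, so these path metrics vary continuously in the uniform topology. By Lemma \ref{l:minimum}, the function $\delta$ attains its minimum at some $(X,\rho)\in\mathcal M'$. Let $\alpha$ be a path of length $\delta$ joining two odd branch points $p$ and $p'$.

By Theorem \ref{t:Gulliver}, a small metric ball $W$ around $p$ is a cyclic covering, of some degree $k$, of a small geodesic disc $\Delta$ in an embedded minimal surface. It is branched only over the centre. The path $\alpha$ leaves $W$ along a lift of a radius of $\Delta$ and does not come back.

Choose a point $w$ in the interior of this radius. Replace $W$ by the $k$-fold cyclic covering of $\Delta$ branched over $w$. This is possible because the two coverings are isomorphic near $\partial\Delta$. Performing the replacement equivariantly, we obtain a new point $X'\in\Teich$ and a weakly conformal harmonic map $\tilde X'\to\Hyp^3$. It has the same holonomy, the same area and the same branching orders as $f_{X,\rho}$. So $(X',\rho)\in\mathcal M'$.

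In $X'$, lift the part of the radius between $\partial\Delta$ and $w$, starting from the point where $\alpha$ leaves $W$. This lift ends at the new branch point. Together with $\alpha\setminus W$, it forms a path of length less than $\delta$ between two odd branch points, a contradiction.
\end{proof}

Since $Z\subset U$, Lemma \ref{l:merging} completes the proof of Proposition \ref{p:loxodromic}.

\section{Density of holonomies}

We can now prove the Main Theorem. Set $U=\Rep\setminus\overline{\mathcal O}$. This set is invariant under $\MCG(S)$, and it is regular because it is the complement of the closure of an open set. Suppose that it is not empty.

\subsection{The case where some curve is elliptic}

If a representation in $U$ sends a curve to an elliptic element, then $U$ contains a unitary representation by Proposition \ref{p:elliptic}. This contradicts Proposition \ref{p:unitary}.

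\subsection{The case where every curve is loxodromic}

Otherwise, Proposition \ref{p:loxodromic} provides a representation in $U$ with a non-constant weakly conformal harmonic map whose branch points all have even order. By Lemma \ref{l:even}, this representation belongs to $\overline{\mathcal O}$, which is again a contradiction.

Hence the open set $\mathcal O$, which consists of holonomies of minimal immersions, is dense in $\Rep$. \qed

\begin{rmk}
The proof of Proposition \ref{p:unitary} works over any Riemann surface $X$. The argument of the first case therefore still applies if $\mathcal O$ is replaced by the holonomies of the points of $\HH'$ lying over a given non-empty open subset of the moduli space of Riemann surfaces. So a representation in $\Rep$ with an elliptic curve is a limit of holonomies of minimal immersions whose unmarked conformal structures converge to any prescribed Riemann surface of genus $g$.
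\end{rmk}

\end{document}
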